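\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oM}{\overline{M}}
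\newcommand{\ocM}{\overline{\mathcal{M}}}
\newcommand{\SBB}{\overline{X}^{\rm SBB}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lin}[1]{\langle #1\rangle}

\begin{document}

\title[Log minimal compactifications of every type]{Log minimal compactifications of locally symmetric varieties of every type, and applications to weak K-moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct semi-toric compactifications for arithmetic quotients of arbitrary Hermitian symmetric domains. We prove that they are exactly the log canonical log minimal compactifications, projective or not, and that the toroidal ones are those of klt type. As an application, we prove Odaka's conjecture that the normalized good moduli space of a weak K-moduli Artin stack is semi-toric, provided that the period map is birational. This covers abelian varieties and irreducible holomorphic symplectic manifolds.
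\end{abstract}

\maketitle

\section{Introduction}

A locally symmetric variety $X=\Gamma\backslash D$ has many compactifications. We compare two classes of them:
\begin{enumerate}
\item those built from cones at the cusps, namely the Satake-Baily-Borel compactification $\SBB$ (\cite{BB}), the toroidal compactifications (\cite{AMRT}), and Looijenga's semi-toric compactifications, which interpolate between the two (\cite{Loo2,Loo3,Loo4});
\item the log minimal models of the minimal model program (MMP).
\end{enumerate}

Throughout, $\mathbb G$ is a connected adjoint semisimple $\Q$-group without compact $\Q$-factors whose symmetric space $D$ is Hermitian, and $\Gamma\subset{\rm Aut}(D)$ is any group commensurable with the image of $\mathbb G(\mathbb Z)$. A {\it compactification} $\oX$ is a normal compact complex space which contains $X$ as the complement of a nowhere dense analytic subset. Borel's extension theorem \cite{Bor}, applied to a resolution of a finite cover, shows that $\oX$ is bimeromorphic to $\SBB$. So it is an algebraic space, though not necessarily a scheme. Let $\Delta$ be the reduced sum of the divisors in $\oX\setminus X$, and put
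$$B=\sum_i\frac{d_i-1}{d_i}\overline{B_i},$$
where the $B_i$ are the branch divisors of $D\to X$ and the $d_i$ their branch degrees. We call $\oX$ {\it log minimal} if $(\oX,B+\Delta)$ is log canonical (lc) and $K_{\oX}+B+\Delta$ is nonnegative on every curve.

By Mumford \cite{Mum77}, the compactifications of the first class are log minimal. Our starting point is the following converse.

\begin{Thm}[{Odaka \cite[Theorem 3.1]{Od22}}]\label{old}
Suppose that $\mathbb G(\R)$ is simple and $\oX$ is projective.
\begin{enumerate}
\item If $\Gamma$ is neat and $(\oX,\Delta)$ is a $\Q$-factorial dlt log minimal model, then $\oX$ is toroidal, with a regular fan.
\item If $D$ is a ball or a domain of type IV, then $\oX$ is semi-toric if and only if it is log minimal.
\end{enumerate}
\end{Thm}

The statement in {\it loc.\,cit.} also comments on non-projective $\oX$, but the proof rests on the flop theorem of \cite{Has}, which needs projectivity. Odaka expected the restriction on the type to be unnecessary. It has two sources. First, Looijenga worked out the global theory only for balls and type IV domains, remarking in \cite{Loo4} that it generalizes. Second, Alexeev-Engel \cite[Theorem 7.18 of arXiv v2]{AE} proved that the semi-toric compactifications are those lying between a toroidal one and $\SBB$, but only in type IV (see \cite{AEH} for balls). We remove all these restrictions.

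\begin{Thm}[Theorems \ref{classify} and \ref{main}]
For every $X=\Gamma\backslash D$, the assignment $\fS\mapsto\oX^{\fS}$ is a bijection from the set of semi-fans (Definition \ref{semifan}) to the set of log minimal compactifications of $X$, projective or not. A compactification is toroidal if and only if it is log minimal and $(\oX,B)$ is of klt type.
\end{Thm}

We also show that, among the compactifications dominating $\SBB$, the semi-toric ones are detected in codimension one. This allows us to prove \cite[Conjecture 4.1]{Od22} on weak K-moduli Artin stacks whenever the period map is birational (Theorem \ref{moduli}). Nothing is assumed on the singularities of the moduli space.

The paper is organized as follows. In \S\ref{sec.semifan} we define semi-fans in every type, construct their compactifications, and extend the Alexeev-Engel theorem. The construction uses Poincar\'e series, as in \cite{BB,Loo4}, and the classification starts from the contractions of toric and abelian strata, as in \cite{AE}. In \S\ref{sec.mmp} we prove the birational characterization. In place of flops we use multivalued vector fields near the cusps. On a dlt modification they become single valued after a finite cover, in the spirit of the treatment of flat bundles in \cite{GKP}. The last section deals with weak K-moduli. Theorem \ref{old} is not used.

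\section{Semi-toric compactifications of arbitrary type}\label{sec.semifan}

\subsection{Review of the boundary}
The facts recalled here without proof are in \cite[Chapter III]{AMRT} and \cite[Chapters 4, 6]{Pink}.

Let $F$ be a rational boundary component, where $F=D$ is allowed. Let $W(F)$ be the unipotent radical of its normalizer $N(F)$ and $U(F)$ the center of $W(F)$. Write $\fw(F)\supset\fu(F)$ for their real Lie algebras and put $\fv(F)=\fw(F)/\fu(F)$. We have the open cone $C(F)\subset\fu(F)$, the domain $D(F)=U(F)_\C D$ in the compact dual $\check D$, and an $N(F)$-equivariant map $\im\colon D(F)\to\fu(F)$ with
$$\im(\exp(iy)z)=\im z+y,\qquad D=\im^{-1}C(F).$$
Write $F\le F'$ if $F\subset\overline{F'}$. The convex cone $C^+(F)=\bigsqcup_{F'\ge F}C(F')$ has the $C^+(F')$ as its faces. For a convex cone $\sigma\subset C^+(F)$, let $\lin\sigma$ be its span, $\sigma^\circ$ its relative interior, and $F_\sigma$ the component with $\sigma^\circ\subset C(F_\sigma)$.

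A {\it fan} $\Sigma$ is a $\Gamma$-admissible decomposition of $\mathcal C=\bigsqcup_FC(F)$ into rational polyhedral cones. Every polyhedral cone in $C^+(F)$ is covered by finitely many cones of $\Sigma$.

Each $z\in D(F)$ defines a mixed Hodge structure on ${\rm Lie}\,\mathbb G$. Its $W_{-2},W_{-1},W_0$ are the Lie algebras of $U(F),W(F),N(F)$, and its Hodge piece $\mathsf F^0_z$ is the isotropy algebra of $z\in\check D$. The space $\fu(F)$ has type $(-1,-1)$, and $\fv(F)$ acquires a complex structure $J_b$ depending only on the image $b\in F$ of $z$. Let $P(F)$ be the smallest normal $\Q$-subgroup of $N(F)$ through which these structures factor. Its unipotent radical is $W(F)$, and $P(F)\subset P(F')$ for $F\le F'$.

By an {\it ideal at $F$} we mean a $P(F)$-stable rational subspace $\fa\subset\fw(F)$. It is a mixed Hodge substructure for every $z$, and it is graded by any rational weight cocharacter of $P(F)$. Thus giving $\fa$ amounts to giving rational subspaces $\fa^U\subset\fu(F)$ and $\fa^V\subset\fv(F)$ such that $\fa^V$ is stable under all $J_b$ and $[\fa^V,\fv(F)]\subset\fa^U$.

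Let $D(F)/\fa$ be the quotient of $D(F)$ by $\exp(\fa+i\fa^U)$. The orbits form a holomorphic foliation $\cF(\fa)$ with tangent spaces $\fa_\C/\mathsf F^0_z\fa_\C$, of dimension $\dim\fa^U+\frac12\dim\fa^V$. By strictness, $\cF(\fa\cap\fa')=\cF(\fa)\cap\cF(\fa')$. Hence $\fa$ is determined by $\cF(\fa)$ at any one point.

\begin{Lem}\label{cusps}
Let $F\le F'$.
\begin{enumerate}
\item If $\fa$ is an ideal at $F'$, then $\fa\cap\fw(F)$ is an ideal at $F$, and the two define the same foliation on $D$.
\item If $s\in C(F)$, $u\in C(F')$ and $y\in\fw(F')\cap\fu(F)$, then $s+y+tu\in C(F)$ for $t\gg0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The space $\fa$ is $P(F)$-stable. It lies in ${\rm Lie}\,N(F)$, because $W(F')$ fixes $\overline{F'}$ pointwise. So $[{\rm Lie}\,P(F),\fa]\subset\fa\cap{\rm Lie}\,P(F)$. The right side is a Lie ideal of ${\rm Lie}\,P(F)$ consisting of nilpotent elements, hence lies in $\fw(F)$. Therefore $\fa/(\fa\cap\fw(F))$ has type $(0,0)$, and $\fa_\C=\mathsf F^0_z\fa_\C+(\fa\cap\fw(F))_\C$.

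(2) Take $z\in D$ with $\im z=s$. Since $W(F')_\C$ preserves $D(F')$, we have $\exp(iy)z\in D(F')$. So $\exp(itu+iy)z\in D$ for $t\gg0$.
\end{proof}

Now let $\Gamma$ be neat and $\Sigma$ regular, and put $Y=\oX^\Sigma$. The space $\cT=(\Gamma\cap W(F))\backslash D(F)$ is a torsor under $T=(\Gamma\cap U(F))\backslash U(F)_\C$ over a family $\cA\to F$ of abelian varieties. The quotient $\cT/\fa$ is again a torus torsor, over $\cA/\fa^V$. We regard characters of $T$ as linear forms $\ell$ on $\fu(F)$. The functions $\phi$ of weight $\ell$ are the sections of a line bundle $L_\ell$ on $\cA$, with norm $|\phi|e^{2\pi\ell\circ\im}$. The Chern class of $L_\ell$ on $\cA_b$ is a Hermitian form $H_\ell$ on $(\fv(F),J_b)$. It is linear in $\ell$, and its imaginary part is $\ell([\ ,\ ])$ up to sign.

The cones $\delta\in\Sigma$ in $C^+(F)$ define a relative torus embedding of $\cT$, with strata $S_\delta=\cT/\lin\delta$. We call $\delta$ {\it inner} if $F_\delta=F$. In this case $\overline{S_\delta}\to\cA$ is a bundle of complete toric varieties. The interior $\cU$ of the closure of $(\Gamma\cap W(F))\backslash D$ contains the inner strata, and there is a local isomorphism $e\colon\cU\to Y$.

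An ideal $\fa\supset\lin\delta$ induces a foliation on $S_\delta$, again denoted by $\cF(\fa)$. In every chart, $S_\delta\cap\cU$ is the image of $D$ under $z\mapsto\lim_{t\to\infty}\exp(itu)z$, where $u\in\delta^\circ$. So Lemma \ref{cusps}(1) also compares the foliations of a stratum in different charts. In particular, the fibers of $S_\delta\cap\cU\to\SBB$ define the foliation $\cF(\fw(F_\delta)\cap\fw(F))$.

Let $\Gamma^F\subset\Gamma$ be the subgroup fixing $F$ pointwise. The group $\Lambda(F)=\Gamma^F/(\Gamma\cap W(F))$ acts freely and properly discontinuously on $\cU$, with finitely many orbits of cones. The fiber of $Y\to\SBB$ over the image of $b\in F$ is the quotient by $\Lambda(F)$ of the union of the inner strata over $b$. A subgroup of finite index in $\Lambda(F)$ is represented by elements of a rational Levi subgroup, which act linearly on the fibers of $D(F)\to F$. Hence:
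\begin{equation}\label{finite}
\parbox{0.82\textwidth}{a subgroup of $\Lambda(F)$ which preserves $\fa$, and acts through finite groups on $\fu(F)/\fa^U$ and $\fv(F)/\fa^V$, acts through a finite group on $\cT/\fa$.}
\end{equation}

\subsection{Semi-fans}
A {\it chamber at $F$} is a convex union $\rho\subset C^+(F)$ of cones of a fan, with $\lin\rho=\fu(F)$. It is locally polyhedral at the points of $C(F)$. A {\it wall} of $\rho$ is a facet $\omega$ which meets $C(F)$. We write $\ell_\omega$ for an inward normal.

\begin{Def}\label{semifan}
A {\it semi-fan} $\fS$ consists of the following $\Gamma$-invariant data.
\begin{itemize}
\item A collection of convex cones, closed under taking faces, whose relative interiors partition $\mathcal C$. Each lies in some $C^+(F)$, and all are unions of cones of some one fan $\Sigma$.
\item For each of these cones $\sigma$, an ideal $\fw_\sigma$ at $F_\sigma$ with $\fw_\sigma^U=\lin\sigma$. We put $\fv_\sigma=\fw_\sigma^V$.
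\end{itemize}
For every $F$ and every chamber $\rho\in\fS$ at $F$ we require the following.
\begin{enumerate}[(S1)]
\item For each wall $\omega$, the form $H_{\ell_\omega}$ is positive semidefinite on $\fv_\rho$, and its null space $\fv_{\rho,\omega}\subset\fv_\rho$ satisfies $[\fv_{\rho,\omega},\fv(F)]\subset\lin\omega$. Let $\fw_{\rho,\omega}$ be the ideal given by $\lin\omega$ and $\fv_{\rho,\omega}$.
\item The stabilizer of $\rho$ in $\Gamma^F$ acts on $\fv(F)/\fv_\rho$ through a finite group.
\item For each face $\tau$ of $\rho$, the ideal $\fw_\tau\cap\fw(F)$ equals
$$\fw_{\rho,\tau}:=\fw(F_\tau)\cap\fw_\rho\cap\bigcap_{\text{walls }\omega\supset\tau}\fw_{\rho,\omega}.$$
\end{enumerate}
The associated {\it semi-toric compactification} is
$$\oX^{\fS}=\Gamma\backslash\bigsqcup_{\sigma\in\fS}D(F_\sigma)/\fw_\sigma.$$
There is an evident surjection $\oX^\Sigma=\Gamma\backslash\bigsqcup_{\delta\in\Sigma}D(F_\delta)/\lin\delta\to\oX^\fS$. We give $\oX^\fS$ the quotient topology and the sheaf of functions whose pullbacks are holomorphic. Refining $\Sigma$ does not change this ringed space.
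\end{Def}

\begin{Ex}
The cones $C^+(F)$ with the ideals $\fw(F)$ give $\SBB$, and a fan with all $\fv_\sigma=0$ gives its toroidal compactification. For a ball, a semi-fan is a choice of an abelian subvariety at each cusp, subject to (S2). In type IV, the ideal at an isotropic plane $J$ corresponds to a subspace between $J$ and $J^\perp$, and (S3) says that this is Looijenga's support space. So we recover the compactifications of \cite{Loo3,Loo4}. For a general domain a cusp has both walls and an abelian part, and (S1) ties them together.
\end{Ex}

\begin{Thm}\label{classify}
\begin{enumerate}
\item For every semi-fan, $\oX^\fS$ is a compactification of $X$, and there are morphisms $\oX^\Sigma\to\oX^\fS\to\SBB$.
\item Every compactification which is dominated by a toroidal one and dominates $\SBB$ is $\oX^\fS$ for a unique semi-fan $\fS$.
\end{enumerate}
\end{Thm}

Let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite index. A semi-fan for $\Gamma$ is a $\Gamma$-invariant semi-fan for $\Gamma'$, and a compactification of $X$ is the quotient by $\Gamma/\Gamma'$ of its normalization in $\Gamma'\backslash D$. In view of the uniqueness in (2), it suffices to treat $\Gamma'$. For the rest of this section, $\Gamma$ is neat and $\Sigma$ is regular.

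\begin{Lem}\label{convex}
Let $\tau\subset\sigma$ be faces of a chamber $\rho$ at $F$, with $F_\sigma=F$. Let $R_\sigma$ be the set of walls of $\rho$ which meet $\sigma\cap C(F)$.
\begin{enumerate}
\item We have $\lin\tau=\fu(F_\tau)\cap\bigcap_{\omega\supset\tau}\lin\omega$.
\item If $y\in\fw(F_\tau)\cap\fu(F)$ lies in $\lin\omega$ for all $\omega\in R_\sigma$ containing $\tau$, then it lies in $\lin\omega$ for all walls containing $\tau$.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix $s\in\sigma^\circ$ and $u\in\tau^\circ$. Let $\Pi\subset C^+(F)$ be a polyhedral cone containing $s$. The cone $\rho\cap\Pi$ is polyhedral, and each point of $C(F)$ lies on finitely many walls. So only finitely many walls meet $\Pi\cap C(F)$. Their inequalities $\ell_\omega\ge0$ cut out $\rho\cap\Pi$ in $\Pi$, since a segment from $s$ to a point of $\Pi\setminus\rho$ leaves $\rho$ at a point of $C(F)$.

For (1), let $y$ lie in the right side, and let $\Pi$ be spanned by $s$ and $u\pm\epsilon y$ with $\epsilon$ small. For still smaller $\epsilon'$, the points $u\pm\epsilon'y$ satisfy the finitely many inequalities. So they lie in $\rho$, hence in $\tau$.

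In (2) we have $y\in\lin\sigma$, since $R_\sigma$ contains the walls through $\sigma$. By Lemma \ref{cusps}(2), $s+y+t_0u\in C(F)$ for some $t_0$. Let $\Pi\subset\lin\sigma$ be spanned by this point, $s$ and $u$. A wall meeting $\Pi\cap C(F)$ belongs to $R_\sigma$, so it has $\ell_\omega(u)>0$ or $\ell_\omega(y)=0$. Thus $s+y+tu\in\rho$ for $t\gg0$, and $\ell_\omega(s+y)\ge0$ for every wall $\omega\supset\tau$. The same holds for all real multiples of $y$, so $\ell_\omega(y)=0$.
\end{proof}

\subsection{Local contractions}
The next proposition is used for both parts of Theorem \ref{classify}. A {\it disc} means a holomorphic map from the unit disc.

\begin{Prop}\label{local}
Let $\rho$ be a chamber at $F$ and $\sigma$ a face with $F_\sigma=F$. Assume one of the following.
\begin{enumerate}[(a)]
\item $\rho$ belongs to a semi-fan.
\item $\sigma=\rho$, distinct $\Lambda(F)$-translates of $\rho$ have disjoint interiors, and we are given an ideal $\fw_\rho\supset\fu(F)$ which is preserved by the stabilizer of $\rho$ and satisfies {\rm (S1)} and {\rm (S2)}.
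\end{enumerate}
Let $\widetilde\Phi$ be a fiber of $\bigcup_{\delta^\circ\subset\sigma^\circ}S_\delta\to\cT/\fw_\sigma$, and $\Lambda\subset\Lambda(F)$ its stabilizer. Then $\Phi=e(\widetilde\Phi)\simeq\Lambda\backslash\widetilde\Phi$ is a compact connected analytic set. It has arbitrarily small neighborhoods $\cN=\Lambda\backslash\widetilde\cN$ in $Y$, with $\widetilde\cN\subset\bigcup_{\delta\subset\sigma}S_\delta$, and proper holomorphic maps $h$ from $\cN$ to a ball, such that $h^{-1}(0)=\Phi$ and the following holds:
\begin{equation}\label{star}
\parbox{0.82\textwidth}{if $\tau$ is a face of $\sigma$ and $\delta^\circ\subset\tau^\circ$, a disc in $S_\delta\cap\widetilde\cN$ is contracted by $h$ if and only if it is tangent to $\cF(\fw_{\rho,\tau})$.}
\end{equation}
\end{Prop}

\begin{proof}
\setcounter{Step}{0}
Let $\rho'$ run over the finitely many chambers of the semi-fan at $F$ which contain $\sigma$. In case (b) we take only $\rho'=\rho$. The interior $\Omega$ of their union contains $\sigma^\circ$.

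\begin{Step}[Compactness]
The stabilizer $\Lambda_\sigma$ of $\sigma$ permutes the $\rho'$ and their walls through $\sigma$. So it acts through a finite group on $\fu(F)/\lin\sigma$ and, by (S2), on $\fv(F)/\bigcap\fv_{\rho'}$.

We check that $\bigcap\fv_{\rho'}\subset\fv_\sigma$. For $v\in\bigcap\fv_{\rho'}$, define $y\in\fu(F)$ by $\ell(y)=H_\ell(v,v)$ for all $\ell$. By (S1), $y$ lies in every $\rho'+\lin\sigma$. Modulo $\lin\sigma$, these cones are pointed and cover the whole space, so $y\in\lin\sigma$. Hence $v\in\fv_{\rho,\omega}$ for all $\omega\supset\sigma$, and $v\in\fv_\sigma$ by (S3).

By \eqref{finite}, the kernel $\Lambda_0$ of the action of $\Lambda_\sigma$ on $\cT/\fw_\sigma$ and on the set $\{\rho'\}$ has finite index, and $\Lambda_0\subset\Lambda\subset\Lambda_\sigma$. The set $\widetilde\Phi$ is connected. It is the union of the compact sets $\widetilde\Phi\cap\overline{S_\delta}$ with $\delta^\circ\subset\sigma^\circ$, which form finitely many $\Lambda$-orbits. An element of $\Lambda(F)$ sending a point of $\widetilde\Phi$ into $\widetilde\Phi$ lies in $\Lambda$. So the local isomorphism $\Lambda\backslash\cU\to Y$ is injective on the compact set $\Lambda\backslash\widetilde\Phi$, and hence near it.
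\end{Step}

\begin{Step}[Poincar\'e series]
Take coordinate balls $O'\Subset O$ in $\cT/\fw_\rho=\cA/\fv_\rho$ around the image point of $\widetilde\Phi$. For $\omega\in R_\sigma$, let $\Psi_\omega$ be the set of holomorphic functions on $(\cT/\fw_{\rho,\omega})|_O$ whose weight is a positive multiple of $\ell_\omega$. By (S1), these are the sections of the positive powers of a line bundle which is relatively ample over $O$. So they have no common zero, and their differentials span the cotangent spaces of $(\cT/\fw_{\rho,\omega})|_O$.

Let $\Psi$ be the union of $\cO(O)$ and all the $\Psi_\omega$. Its members pull back to $\cT|_O$ and extend over the strata $S_\delta$ with $\delta\subset\sigma$. Those of $\Psi_\omega$ vanish on $S_\delta$ when $\delta\not\subset\omega$. For $\phi\in\Psi$ with stabilizer $\Lambda_\phi$ in $\Lambda_0$, put
$$P_k(\phi)=\sum_{\gamma\in\Lambda_\phi\backslash\Lambda}(\gamma^*\phi)^k\qquad(k\ge1).$$

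\begin{Claim}
These series converge absolutely and locally uniformly on a $\Lambda$-invariant neighborhood of $\widetilde\Phi$ which is independent of $\phi$.
\end{Claim}

It suffices to sum over $\Lambda_\phi\backslash\Lambda_0$, for $k=1$ and $\phi\in\Psi_\omega$ of weight $\ell$. The stabilizer of $\ell$ in $\Lambda_0$ preserves $H_\ell$ and a lattice in $\fv(F)/\fv_{\rho,\omega}$. The form is definite on $\fv_\rho/\fv_{\rho,\omega}$, and the action is trivial on the orthogonal complement, which is isomorphic to $\fv(F)/\fv_\rho$. So this stabilizer acts on $\cT/\fw_{\rho,\omega}$ through a finite group, by \eqref{finite}. Since $\Lambda_0$ preserves norms and acts trivially on $O$, we get over $O'$
$$\sum_\gamma|\gamma^*\phi|\le c\sum_{\ell'\in\Lambda_0\ell}e^{-2\pi\ell'\circ\im}.$$

Take $u\in\omega\cap\sigma\cap C(F)$. The form $\ell$ is nonnegative on the face $\sigma+\R u$ of the polyhedral cone $\rho'+\R u$. So there is a linear form $m_{\rho'}$ vanishing on $\sigma$ with $\ell+m_{\rho'}\ge0$ on $\rho'$. As $\Lambda_0$ fixes $m_{\rho'}$ and $\rho'$, the same inequality holds for all $\ell'\in\Lambda_0\ell$. Thus the $\ell'$ are uniformly bounded below on a neighborhood of any compact set $Q\subset\Omega$. They are also nonnegative on $\sigma$. It follows that $\ell'\ge\epsilon\|\ell'\|-c'$ on $Q+\sigma$, with constants $\epsilon>0$ and $c'$.

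The $\ell'$ lie in a lattice, so the series converges uniformly on the closure of $\im^{-1}(Q+\sigma)$ over $O'$. For a point of $S_\delta$ with $\delta^\circ\subset\sigma^\circ$, this closure is a neighborhood when $Q$ is suitably chosen. The Claim follows.
\end{Step}

\begin{Step}[The level set]
The power sums of an absolutely summable sequence determine its nonzero terms with their multiplicities. So the values of all $P_k(\phi)$ at a point determine the nonzero values of the $\gamma^*\phi$ there.

Let $\mathcal H$ consist of all $P_k(\phi)$, together with the coordinates of a local embedding of $\SBB$ at the image of $\Phi$. These functions are constant on $\Phi$. Suppose they take the same values at a point $q\in S_\delta$ close to $\widetilde\Phi$. Then $\delta\subset\sigma$ is inner. If $\delta^\circ\not\subset\sigma^\circ$, some $\omega\in R_\sigma$ contains $\delta$ but not $\sigma$. Then some $\phi\in\Psi_\omega$ is nonzero at $q$, while all $P_k(\phi)$ vanish on $\Phi$. This is impossible, so $\delta^\circ\subset\sigma^\circ$.

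The members of $\cO(O)$, and of $\Psi_\omega$ for $\omega\supset\sigma$, include local coordinates of $\cT/\fw_\sigma$, because $\fw_\sigma=\fw_{\rho,\sigma}$. Each of them has finitely many translates, all with the same value on $\widetilde\Phi$. So it takes that value at $q$, and $q\in\widetilde\Phi$.

Hence $\mathcal H$ cuts out $\Phi$ in a neighborhood. By compactness finitely many members suffice. After subtracting constants they define a map $h$, which is proper from a small neighborhood $\cN$ to a small ball.
\end{Step}

\begin{Step}[Contracted discs]
The fibers of $h$ are compact, so all members of $\mathcal H$ are locally constant on them. By the remark on power sums, $h$ therefore contracts a disc if and only if the disc is contracted in $\SBB$ and all $\gamma^*\phi$ are constant on it.

Suppose that a disc in $S_\delta$ is tangent to $\cF(\fw_{\rho,\tau})$. It is contracted in $\SBB$. Its translate by $\gamma\in\Lambda$ is tangent to the foliation of $\fw_{\gamma\rho,\gamma\tau}=\fw_{\rho,\gamma\tau}$, where we use (S3) in case (a). So every $\phi\in\Psi$ is constant on every translate, and $h$ contracts the disc.

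Conversely, a contracted disc is tangent to $\cF(\fa)$, where
$$\fa=\fw(F_\tau)\cap\fw_\rho\cap\bigcap_{\tau\subset\omega\in R_\sigma}\fw_{\rho,\omega}.$$
Let $\omega\supset\tau$ be any wall. Lemma \ref{convex}(2) gives $\fa^U\subset\lin\omega$. Then $[\fa^V,\fv(F)]\subset\lin\omega$, so $\fa^V\subset\fv_{\rho,\omega}$. Hence $\fa=\fw_{\rho,\tau}$.\qedhere
\end{Step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}(1)]
The fibers of $Y\to\oX^\fS$ are the sets $\Phi$ of Proposition \ref{local}(a). By \eqref{star}, (S3) and Lemma \ref{cusps}(1), a disc in a stratum of $\cN$ is contracted by $h$ exactly when it lies in such a fiber. So each connected component of a fiber of $h$ lies in a single fiber $\Phi'$ of $Y\to\oX^\fS$.

Conversely, $h$ is locally constant on $\Phi'\cap\cN$. So the intersection of $\Phi'$ with a fiber of $h$ is open and compact in $\Phi'$, hence empty or all of $\Phi'$. Thus $\cN$ is a union of fibers, and its image in $\oX^\fS$ is the Stein factorization of $h$, a normal complex space. Since $\cN$ is arbitrarily small, $\oX^\fS$ is Hausdorff. The map $Y\to\SBB$ is constant on each $\Phi$, so it descends.
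\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}(2)]
\setcounter{Step}{0}
Let $f\colon Y\to\oX$ be a morphism of compactifications over $\SBB$. Fix $F$ and put $\tilde f=f\circ e$. We repeatedly use the rigidity lemma: if a holomorphic map contracts one fiber of a fiber bundle with connected base and compact connected fibers, then it contracts all fibers.

\begin{Step}[Abelian directions]
Call an inner cone $\delta$ of codimension one {\it contracted} if $\tilde f$ contracts the fibers $\mathbb P^1$ of $\overline{S_\delta}\to\cA$. Adjacency along contracted cones generates an equivalence relation on the maximal cones of $\Sigma$ in $C^+(F)$. Let $\rho$ be the union of one class. For maximal $\delta$ in this class, the map $\cA\simeq S_\delta\to\oX$ is independent of $\delta$. Call it $g$.

The connected components of the fibers of $g$ lie in the fibers $\cA_b$. By rigidity under translations, those in $\cA_b$ are the cosets of an abelian subvariety $A_b$. The map $\cA\to F\times\oX$ is proper. Applying semicontinuity of fiber dimension to this map, and to the projection of its image to $F$, shows that both $\dim A_b$ and $\dim\cA_b-\dim A_b$ are upper semicontinuous. So $\dim A_b$ is constant. Cosets near a coset of $A_b$ lie in a tubular neighborhood of it, so $H_1(A_{b'},\Q)\subset H_1(A_b,\Q)$ for $b'$ near $b$.

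Hence the $A_b$ come from one rational subspace $\fv_\rho$ which is stable under all $J_b$. Together with $\fu(F)$ it gives an ideal $\fw_\rho$. The stabilizer of $\rho$ in $\Lambda(F)$ preserves $g$, and the induced map $\cA_b/A_b\to\oX$ is finite. This gives (S2).
\end{Step}

\begin{Step}[Convexity and positivity]
Fix $a\in\cA_b$, and put $A=a+A_b$ and $x=g(a)$. Over $A$, the closed strata of the maximal cones of the class, and of the contracted cones between them, form a connected $T$-invariant set mapping to $x$. For $\varphi\in\cO_{\oX,x}$, expand $\varphi\circ\tilde f=\sum_\ell\varphi_\ell$ under the compact torus of $T$, on a connected invariant neighborhood of this set. If $\varphi_\ell\ne0$, then $\ell\ge0$ on every maximal cone of the class, by the identity theorem. So $\ell\ge0$ on $\rho$.

Let $\ell$ be the inward normal of a non-contracted inner facet of a cone of the class. Some $\varphi$ is nonconstant on the corresponding $\mathbb P^1$ over $a$. So for some $k>0$, $\varphi_{k\ell}$ is a section of $L_{k\ell}$ near $A$ which is nonzero at $a$. In particular $\ell\ge0$ on $\rho$.

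Conversely, suppose that $y\in C^+(F)$ satisfies all these inequalities, and take a general point $s\in\rho$. The segment $[s,y)$ lies in $C(F)$, passes through finitely many cones and avoids those of codimension two. All the above $\ell$ are positive on it, so it never leaves $\rho$. Hence $y\in\rho$. Thus $\rho$ is a chamber, and each $\ell_\omega$ is one of these $\ell$.

The section $\varphi_{k\ell}$ shows that $H_\ell$ is semidefinite on $\fv_\rho$. Let $A'\subset A_b$ be the abelian subvariety given by its null space. For all $a'\in\cA_b$ near $a$, the bundle $L_{k\ell}|_{a'+A'}$ is numerically trivial and has a nonzero section, so it is trivial. Therefore the homomorphism $\cA_b\to{\rm Pic}^0(A')$ defined by $L_{k\ell}$ is zero. This is the remaining part of (S1).
\end{Step}

\begin{Step}[Comparison with the local contraction]
Apply Proposition \ref{local}(b) to the set $\widetilde\Phi$ over $A$. We claim that $\Phi=f^{-1}(x)$. If $\delta^\circ\subset\rho^\circ$, all $\varphi_\ell$ with $\ell\ne0$ vanish on $S_\delta$. So $\tilde f$ contracts the fibers of $\overline{S_\delta}\to\cA$, and $f(\Phi)=x$.

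Let $q\in S_\delta$ be a point of $\tilde f^{-1}(x)$ close to a point $p\in\widetilde\Phi$. Then $\delta\subset\rho$ is inner, and $p,q$ lie in one compact connected component of $\tilde f^{-1}(x)\cap\overline{S_\delta}$. Its $T$-translates are contracted by rigidity. They meet $\widetilde\Phi$, so they map to $x$. Thus the closure of $Tq$ maps to $x$. This forces $\delta^\circ\subset\rho^\circ$, and the image of $q$ in $\cA$ lies in $g^{-1}(x)$, hence in $A$. So $\Phi$ is open and closed in the connected set $f^{-1}(x)$, which proves the claim.

Near $\Phi$, therefore, $f$ and $h$ both contract exactly the compact connected analytic sets. So \eqref{star} holds for $\tilde f$ near $\widetilde\Phi$. If $\delta\subset\rho$ is inner, it holds on all of $S_\delta$. Indeed, $T$ moves any point of $S_\delta$ close to one of the sets $\widetilde\Phi$, preserves the foliations, and by rigidity takes contracted discs to contracted discs.
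\end{Step}

\begin{Step}[The semi-fan]
Let $u\in\mathcal C$, say $u\in\delta^\circ\subset C(F')$. By Step 3 at $F'$, there is a unique ideal $\fw_u\supset\lin\delta$ at $F'$ such that the contracted discs in the stratum of $\delta$ are those tangent to $\cF(\fw_u)$. Let $\rho\ni u$ be one of our chambers at any $F\le F'$, and $\tau$ its face with $u\in\tau^\circ$. Comparing with Step 3 at $F$, by means of Lemma \ref{cusps}(1), gives
\begin{equation}\label{compat}
\fw_u\cap\fw(F)=\fw_{\rho,\tau}.
\end{equation}
Intersecting with $\fu(F')$ and using Lemma \ref{convex}(1), we get $\fw_u^U=\lin\tau$.

Proper faces of $\tau$ have smaller spans. So $\tau^\circ$ is the connected component through $u$ of the set $\{u'\in C(F')\mid\fw^U_{u'}=\fw^U_u\}$, and $\tau$ is its closure in $C^+(F')$. This description does not involve $\rho$ or $F$. Hence the relative interiors of the faces of all our chambers partition $\mathcal C$. By \eqref{compat} with $F=F'$, the ideal $\fw_\tau:=\fw_u$ is independent of $u\in\tau^\circ$. Then \eqref{compat} is (S3), and we have a semi-fan $\fS$.

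The maps $f$ and $Y\to\oX^\fS$ contract the same discs, so $\oX=\oX^\fS$. For any semi-fan with this property, the contracted discs determine the ideals, and the ideals determine the cones as above. This proves uniqueness.\qedhere
\end{Step}
\end{proof}

\section{Characterization via the MMP}\label{sec.mmp}

A prime divisor over $\SBB$ is {\it toroidal} if it is a boundary divisor of some toroidal compactification. We say that $(\oX,B)$ is of {\it klt type} if, \'etale locally, there is a $\Q$-divisor $B'\ge0$ such that $(\oX,B+B')$ is klt.

\begin{Thm}[Classification of log minimal compactifications]\label{main}
Let $X=\Gamma\backslash D$ be of any type, with $\Gamma$ not necessarily neat. Let $\oX$ be a compactification, not necessarily projective.
\begin{enumerate}
\item The following are equivalent.
\begin{enumerate}[(a)]
\item $\oX$ is semi-toric.
\item $\oX$ is dominated by a toroidal compactification and dominates $\SBB$.
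\item $\oX$ dominates $\SBB$, and every component of $\Delta$ is toroidal.
\item $\oX$ is log minimal.
\end{enumerate}
In this case the semi-fan is unique and $K_{\oX}+B+\Delta$ is semiample.
\item $\oX$ is toroidal if and only if it is log minimal and $(\oX,B)$ is of klt type.
\end{enumerate}
\end{Thm}

\begin{Rem}
If $(\oX,B+\Delta)$ is dlt, or locally a finite crepant quotient of a dlt pair, then $(\oX,B)$ is of klt type. So (2) also supplies a converse for non-neat groups, where \cite[Theorem 3.1(2)]{Od22} has one direction only. A dlt toric pair is smooth, so (2) contains Theorem \ref{old}(1), without projectivity or $\Q$-factoriality. By (c), every compactification which is small over $\SBB$ is semi-toric.
\end{Rem}

Besides the negativity lemma \cite[3.39]{KM}, we use three results.
\begin{itemize}
\item For neat $\Gamma$ and smooth toroidal $Y$ with boundary $\Delta_Y$, the divisor $K_Y+\Delta_Y$ is the pullback of an ample line bundle $\mathcal L$ on $\SBB$ (\cite[3.4]{Mum77}).
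\item A quasi-projective lc pair has a projective birational model which is $\Q$-factorial and klt, and extracts only divisors of log discrepancy zero (\cite[Theorem 3.1]{KK}).
\item The smooth locus of a small neighborhood of a singularity of klt type has finite fundamental group (\cite{Braun}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
\setcounter{Step}{0}
\begin{Step}[Reductions]
Let $\oX'$ be the normalization of $\oX$ in a neat Galois cover. Then $K_{\oX'}+\Delta'$ is the pullback of $K_{\oX}+B+\Delta$, and every fan for the subgroup is refined by a fan for $\Gamma$. So each of (b), (c), (d) holds for $\oX$ if and only if it holds for $\oX'$. The same is true of being toroidal, since the fan is unique.

Assuming (d), the klt type conditions are also equivalent. In one direction, pull back the klt boundary $B+(1-\epsilon)\Delta+\epsilon B'$ for small $\epsilon$. In the other, average a klt boundary over the stabilizer of a point and descend.

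So let $\Gamma$ be neat. In this proof, $Y$ and $Y'$ denote smooth projective toroidal compactifications with simple normal crossing boundary. The toroidal divisors are those of log discrepancy zero for $(Y,\Delta_Y)$. Theorem \ref{classify} gives (a)$\Leftrightarrow$(b), and (b)$\Rightarrow$(c) is clear.
\end{Step}

\begin{Step}[Equivalence of (c) and (d)]
Under (c), $K_{\oX}+\Delta$ agrees with the pullback of $\mathcal L$ in codimension one. So it is semiample, and $(\oX,\Delta)$ is crepant to $(Y,\Delta_Y)$, hence lc.

Assume (d). Take a projective common log resolution $p\colon\widehat X\to\oX$, $q\colon\widehat X\to Y$ which is an isomorphism over $X$, with reduced boundary $\widehat\Delta$. Then
$$K_{\widehat X}+\widehat\Delta=p^*(K_{\oX}+\Delta)+E_1=q^*(K_Y+\Delta_Y)+E_2,$$
where $E_1\ge0$ is $p$-exceptional and $E_2\ge0$ is $q$-exceptional. The negativity lemma, applied \'etale locally to $p$ and to $q$, gives $E_1=E_2$. So $\mathcal L$ is numerically trivial on the fibers of $p$, and $\oX$ dominates $\SBB$. Also, the components of $\Delta$ have log discrepancy zero for $(Y,\Delta_Y)$. This is (c).
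\end{Step}

\begin{Step}[Vector fields]
Assume (c). We prove the following.

\begin{Claim}\label{strata}
For every $Y$, the indeterminacy locus of $Y\dashrightarrow\oX$ is a union of strata of $\Delta_Y$.
\end{Claim}

Let $G$ be the normalized graph. Since $Y$ is smooth, the exceptional locus of $G\to Y$ has pure codimension one. So it suffices to show that each boundary divisor $E\subset G$ has log discrepancy zero for $(Y,\Delta_Y)$.

Let $\mathfrak z$ be the centralizer of $\fu(F)$ in ${\rm Lie}\,N(F)$. The corresponding connected group acts on $(\Gamma\cap U(F))\backslash D(F)$, commutes with $T$, and is transitive on $D(F)/U(F)_\C$. So $\mathfrak z_\C\supset\fu(F)_\C$ acts on the torus embedding by logarithmic vector fields which generate the logarithmic tangent bundle. The group $\Gamma^F$ normalizes $\mathfrak z$. Consequently, every point of $\SBB$ has a neighborhood $O$ over which $T_Y(-\log\Delta_Y)$ is generated by the local sections of a local system $\mathcal Z$ of vector fields.

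Take an affine \'etale chart of $\oX$ meeting the image of $E$, and a klt model $Z$ of it which extracts only divisors of log discrepancy zero. By Step 2, the rational map $Z\dashrightarrow Y$ is log \'etale in codimension one. Choose $z\in Z$ in the center of a divisor lying over $E$, and $O$ around the image of $z$.

On a small neighborhood $Z_0$ of $z$, the pullback of $\mathcal Z$ is a local system of holomorphic vector fields outside a set of codimension two. So it extends to the smooth locus of $Z_0$. By \cite{Braun}, it becomes trivial on a finite normal cover $Z_1\to Z_0$ which is \'etale in codimension one. By normality, its sections are holomorphic vector fields on all of $Z_1$.

Let $G_1$ be the normalized graph of $Z_1\dashrightarrow Y$. It maps to $G$, and it contains a prime divisor $E_1$ whose image contains an open subset of $E$. Near a general point of $E_1$, a section of $\mathcal Z$ gives a vector field on $Z_1$ and one on $Y$, and these agree over $X$. The product of their local flows preserves the corresponding branch of the graph, so it lifts to $G_1$. It preserves $E_1$, which is locally the preimage of $\Delta_Y$.

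Therefore the differential $T_{G_1}(-\log E_1)\to T_Y(-\log\Delta_Y)$ is surjective at this point. It factors through $T_G(-\log E)$. So $G\to Y$ is log \'etale at the general point of $E$, and the Claim follows.
\end{Step}

\begin{Step}[Condition (c) implies (b)]
Suppose that no $Y$ dominates $\oX$. By Claim \ref{strata}, for each $Y$ the set of generic points of strata lying in the indeterminacy locus is finite and nonempty. These sets form an inverse system, so we can choose a compatible family of points $\eta_Y$ in them. We check that $R=\bigcup_Y\cO_{Y,\eta_Y}$ is a valuation ring of $\C(X)$.

The boundary equations $z_1,\dots,z_r$ form a regular system of parameters of $\cO_{Y,\eta_Y}$. So a nonzero element $\varphi$ of this ring is a finite sum $\sum u_mz^m$ of distinct monomials with unit coefficients. Blowing up strata gives a model $Y'$ on which these monomials are totally ordered by divisibility at $\eta_{Y'}$. Let $z^{m_0}$ be a smallest one.

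The residue field of $\eta_{Y'}$ is the function field of a torus over the residue field of $\eta_Y$, and $\varphi/z^{m_0}$ restricts to a nonzero Laurent polynomial on this torus. So $\varphi$ is a unit times a monomial in $R$. Any two monomials become comparable after further blowups. Hence $R$ is a valuation ring.

Since $\oX$ is proper, the generic point extends to a morphism ${\rm Spec}\,R\to\oX$. By finite presentation, this factors through some ${\rm Spec}\,\cO_{Y,\eta_Y}$. That contradicts the choice of $\eta_Y$, and (1) is proved.
\end{Step}

\begin{Step}[Proof of (2)]
Toric singularities are of klt type. Conversely, let $\oX=\oX^\fS$ be of klt type. Let $\rho\in\fS$ be a chamber and $\Phi=\Lambda\backslash\widetilde\Phi$ the fiber of $Y\to\oX$ over a point $x$ of its stratum.

The group $\pi_1(\Phi)$ is the fundamental group of the preimage in $Y$ of a small neighborhood of $x$. This is a quotient of the fundamental group of the smooth locus of that neighborhood, so it is finite. Since $\widetilde\Phi$ is a connected covering of $\Phi$, both $\Lambda$ and $\pi_1(\widetilde\Phi)$ are finite.

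The first fact shows that $\rho$ is a finite union of cones of $\Sigma$, hence polyhedral. The second shows that $\fv_\rho=0$, because $\widetilde\Phi$ maps, with a section, onto a coset of the abelian variety given by $\fv_\rho$. By (S3), all $\fv_\sigma$ vanish. So $\fS$ is a fan and $\oX$ is its toroidal compactification.\qedhere
\end{Step}
\end{proof}

\section{Weak K-moduli with continuous isotropy}\label{sec.moduli}

By a {\it weak K-moduli stack} we mean an irreducible Artin stack $\ocM$ of finite type over $\C$ with the following data and properties.
\begin{itemize}
\item It carries a $\Q$-Gorenstein family of $n$-dimensional polarized semi-log-canonical (slc) varieties with $K\sim_\Q0$, whose general member is klt.
\item Each polarized variety occurs over at most countably many points of $\ocM$.
\item It has a proper good moduli space $\oM$ in the sense of \cite{Alp}.
\end{itemize}
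The second condition is weaker than the effectivity required in \cite{logmin}. For a proper Deligne-Mumford stack, $\oM$ is the coarse moduli space.

\begin{Def}
We say that $\ocM$ is {\it uniformized by} $X=\Gamma\backslash D$ if there are a birational map $\oM\dashrightarrow X$ and a homogeneous $\Q$-variation of Hodge structure $\mathbb V$ of weight $n$ on $D$ such that:
\begin{enumerate}
\item $\mathbb V^{n,0}$ is a line, and it defines an embedding $\check D\subset\mathbb P(\mathbb V_\C)$;
\item over a finite \'etale cover of a dense open substack, the pullback of $\mathbb V$ is a direct summand of the variation given by $H^n$ of resolutions of the index one covers of the fibers.
\end{enumerate}
\end{Def}

\begin{Ex}
For polarized abelian varieties, take $\mathbb V=\bigwedge^nH^1$. For polarized irreducible holomorphic symplectic manifolds, take $\mathbb V={\rm Sym}^{n/2}H^2_{\rm prim}$. Here the period map is birational by the Torelli theorem \cite{Ver,Mar}. For Enriques manifolds, take the same symmetric power of the rational isotypic part of $H^2$ of the universal cover which contains $H^{2,0}$. In this last case we assume, and do not prove, that the period map is birational onto an arithmetic quotient. This is implicit in calling $\oM$ a semi-toric compactification.
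\end{Ex}

With this proviso, the next theorem settles \cite[Conjecture 4.1]{Od22}. In this setting it also removes from \cite[Corollary 3.2]{Od22} the hypotheses on the type, on log canonicity and on mixed Hodge structures.

\begin{Thm}\label{moduli}
If a weak K-moduli stack is uniformized by $X$, then the normalization $\oM^\nu$ is a semi-toric compactification of $X$.
\end{Thm}

We verify condition (c) of Theorem \ref{main}. The Du Bois argument in Step 1 is known for K3 surfaces (\cite[3.15]{AET}; see also \cite{BFMT}). Step 3 is a logarithmic version of the lifting of vector fields by Kawamata \cite{Kaw} and Ambro \cite{Amb}. We use the following theorem of Steenbrink \cite{Ste}. For a projective semistable family $\tilde\pi\colon\widetilde\cX\to S$ with smooth discriminant, the sheaves $R^q\tilde\pi_*\Omega^p_{\widetilde\cX/S}(\log)$ are locally free, and they are the Hodge bundles of the canonical extension.

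\begin{proof}
\setcounter{Step}{0}
We may replace $\ocM$ by its normalization $\ocM^\nu$ as the base of the family. This stack has a good moduli space which is finite and surjective over $\oM^\nu$. For a normal variety $S\to\ocM^\nu$, let $\pi\colon\cX\to S$ be the index one cover of the induced family, formed \'etale locally on $S$. Its fibers are connected and slc, $\omega_{\cX/S}$ has a generator $\alpha$, and the original family is its quotient by a cyclic group. Let $L$ be the pullback of the polarization.

When $S$ is smooth and the general fiber is klt, $\cX$ is canonical over the codimension one points of $S$, by inversion of adjunction. In particular its singularities there are rational.

\begin{Step}[The morphism to $\SBB$]
Let $S$ be a smooth chart of $\ocM^\nu$ and $s\in S$. The limits of the period map along curves through $s$ form a connected closed subvariety of $\SBB$. To extend the period map over $s$, it suffices to show that this set is countable.

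Restrict $\cX$ to such a curve, make a base change, and take a semistable resolution $\widetilde\cX$ with central fiber $\widetilde X_s$. The slc fiber $X_s$ is Du Bois (\cite[6.32]{Kol}) and $\cX$ has rational singularities. So the specialization map ${\rm sp}\colon H^n(X_s,\Q)\to H^n_{\lim}$ induces
$${\rm gr}^0_{\mathsf F}H^n(X_s)=H^n(\cO_{X_s})\simeq H^n(\cO_{\widetilde X_s})={\rm gr}^0_{\mathsf F}H^n_{\lim}.$$
These spaces have dimension one. By Hodge symmetry, in Deligne's bigrading, $\lambda=\bigoplus_pI^{p,0}H^n(X_s)$ is a line, and ${\rm sp}$ maps it onto the line $\bigoplus_pI^{p,0}H^n_{\lim}$. Let $N$ be the logarithm of the monodromy. The line $\mathsf F^nH^n_{\lim}$ is $I^{n,k}$ for some $k\ge0$. Thus $N^{k+1}\mathsf F^n=0$ and $N^k\mathsf F^n=I^{n-k,0}={\rm sp}(\lambda)$.

Write the lifted period map as $\exp(\zeta N)\psi(e^{2\pi i\zeta})$, with $N\in C(F)$ and $\psi(0)\in D(F)$. The limit in $\SBB$ is represented by the image of $\psi(0)$ in $F$, which is
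$$\lim_{y\to\infty}\exp(iyN)\psi(0)=N^k\mathsf F^n\in\check D\subset\mathbb P(\mathbb V_\C).$$
So it is represented by the image of the fixed line $\lambda$ under a $\Q$-linear map $H^n(X_s,\Q)\to\mathbb V_\Q$. There are only countably many such maps.

Hence we get a morphism $\ocM^\nu\to\SBB$, which factors through the good moduli space. That space is finite over the normal space $\oM^\nu$, so $\oM^\nu\dashrightarrow\SBB$ is a morphism.
\end{Step}

\begin{Step}[Reduction to a lifting problem]
Let $E\subset\oM^\nu$ be any prime divisor. Blowing up its preimage in a chart, we find a smooth affine $S$ dominating $\ocM^\nu$, with a smooth divisor $S_0=(t=0)$ dominating $E$. We freely take finite covers of $S$ and shrink it around the generic point of $S_0$.

Let $X'\to X$ be a neat Galois cover to which $\mathbb V$ descends with unipotent local monodromy. The period map extends to a morphism $p\colon S\to Y$ to a smooth toroidal compactification of $X'$. If $p(S_0)$ lies in the boundary, we subdivide the fan at the ray of the monodromy, so that $p(S_0)$ lies in the smooth locus of $\Delta_Y$.

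\begin{Claim}\label{rigid}
A vector field $\xi_0$ on $S_0$ which is tangent to the fibers of $p|_{S_0}$ is tangent to the fibers of $S_0\to E$.
\end{Claim}

Granting this, $\dim p(S_0)\ge\dim X-1$. So $E$ is a divisor of $X$ or a toroidal divisor. In particular, $\oM^\nu\to\SBB$ has no exceptional divisor over the $\Q$-factorial variety $X$, and is therefore an isomorphism over $X$. Thus $\oM^\nu$ is a compactification satisfying (c), and the theorem follows. It remains to prove Claim \ref{rigid}.
\end{Step}

\begin{Step}[Lifting $\xi_0$]
Put $\cX_0=\pi^{-1}(S_0)$. The fibers are nodal in codimension one. So on an open set $\cX^\circ$ whose complement has codimension at least two in $\cX_0$, the map $\pi$ is smooth or locally of the form $xy=t^k$. Take a log resolution which is toroidal over $\cX^\circ$. Then apply semistable reduction \cite{KKMS}, which consists of a base change and a toroidal modification. We obtain $\mu\colon\widetilde\cX\to\cX$, semistable over $S$, such that $\alpha$ generates $\omega_{\widetilde\cX/S}$ over $\cX^\circ$.

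Extend $\xi_0$ to a logarithmic vector field $\xi$ on $S$. After subtracting a multiple of $t\partial_t$, its image in $p^*T_Y(-\log\Delta_Y)$ vanishes along $S_0$. Canonical extensions commute with pullback, so the logarithmic Higgs field $\theta$ satisfies $\theta(\xi)\alpha\equiv0$ modulo $t$.

The Higgs field is the cup product with the logarithmic Kodaira-Spencer class. So, up to sign, $\theta(\xi)\alpha$ is the coboundary of $\xi\otimes\alpha$ for the sequence
$$0\to\Omega^{n-1}_{\widetilde\cX/S}(\log)\to T_{\widetilde\cX}(-\log\widetilde\cX_0)\otimes\omega_{\widetilde\cX/S}\to\tilde\pi^*T_S(-\log S_0)\otimes\omega_{\widetilde\cX/S}\to0.$$
Hence, after restriction to $\widetilde\cX_0$, the section $\xi\otimes\alpha$ lifts to the middle term. Dividing by $\alpha$ gives a derivation of $\mu_*\cO_{\widetilde\cX_0}=\cO_{\cX_0}$ on $\cX^\circ\cap\cX_0$ which lifts $\xi_0$. Since $\cX_0$ satisfies Serre's condition $S_2$, it extends to $\cX_0$.

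Averaging over the cyclic group gives a lift of $\xi_0$ to the original family over $S_0$. By properness, its flow trivializes that family along any small integral curve of $\xi_0$.
\end{Step}

\begin{Step}[The polarization]
Cup product with $c_1(\mu^*L)$ is a morphism $H^{n-1}\to H^{n+1}(1)$ of polarizable variations. It is bijective from $H^{n-1,0}$ to $H^{n,1}$, since $\mu^*L$ has a semipositive form which is generically positive on the fibers. By semisimplicity it remains bijective on the canonical extensions:
$$\tilde\pi_*\Omega^{n-1}_{\widetilde\cX/S}(\log)\xrightarrow{\ \simeq\ }R^1\tilde\pi_*\omega_{\widetilde\cX/S}\simeq R^1\pi_*\cO_\cX.$$
A section on the left is the contraction of $\alpha$ with a vertical vector field on $\cX$. Up to sign, its image is the contraction of that vector field with the Atiyah class of $L$.

All the sheaves $R^q\pi_*\cO_\cX\simeq R^q\tilde\pi_*\omega_{\widetilde\cX/S}$ are locally free, so they commute with base change. Hence contraction with the Atiyah class maps $H^0(X_s,T_{X_s})$ onto $H^1(X_s,\cO_{X_s})$ for $s\in S_0$. Taking invariants gives the same for the original fibers. So the orbit of the polarization of such a fiber under its automorphism group is open in its Picard scheme.

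Together with Step 3, this shows that the polarized fibers along a small integral curve of $\xi_0$ are all isomorphic. The image of the curve in $\oM$ is then countable and connected, so it is a point. This proves Claim \ref{rigid}.\qedhere
\end{Step}
\end{proof}

\begin{thebibliography}{BFMT25}

\bibitem[AE23]{AE}
V.~Alexeev, P.~Engel, Compact moduli of K3 surfaces, Ann.\ of Math.\ 198 (2023), 727--789. arXiv:2101.12186.

\bibitem[AEH21]{AEH}
V.~Alexeev, P.~Engel, C.~Han, Compact moduli of K3 surfaces with a nonsymplectic automorphism, arXiv:2110.13834.

\bibitem[AET19]{AET}
V.~Alexeev, P.~Engel, A.~Thompson, Stable pair compactification of moduli of K3 surfaces of degree 2, arXiv:1903.09742.

\bibitem[Alp13]{Alp}
J.~Alper, Good moduli spaces for Artin stacks, Ann.\ Inst.\ Fourier 63 (2013), 2349--2402.

\bibitem[Amb05]{Amb}
F.~Ambro, The moduli b-divisor of an lc-trivial fibration, Compos.\ Math.\ 141 (2005), 385--403.

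\bibitem[AMRT]{AMRT}
A.~Ash, D.~Mumford, M.~Rapoport, Y.-S.~Tai, Smooth compactifications of locally symmetric varieties, second edition, Cambridge University Press (2010).

\bibitem[BB66]{BB}
W.~Baily, A.~Borel, Compactification of arithmetic quotients of bounded symmetric domains, Ann.\ of Math.\ 84 (1966), 442--528.

\bibitem[BFMT25]{BFMT}
B.~Bakker, S.~Filipazzi, M.~Mauri, J.~Tsimerman, Baily-Borel compactifications of period images and the b-semiampleness conjecture, arXiv:2508.19215.

\bibitem[Bor72]{Bor}
A.~Borel, Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem, J.\ Differential Geom.\ 6 (1972), 543--560.

\bibitem[Bra21]{Braun}
L.~Braun, The local fundamental group of a Kawamata log terminal singularity is finite, Invent.\ Math.\ 226 (2021), 845--896.

\bibitem[GKP16]{GKP}
D.~Greb, S.~Kebekus, T.~Peternell, \'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties, Duke Math.\ J.\ 165 (2016), 1965--2004.

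\bibitem[Has20]{Has}
K.~Hashizume, Relations between two log minimal models of log canonical pairs, Int.\ J.\ Math.\ 31 (2020), 2050103.

\bibitem[Kaw85]{Kaw}
Y.~Kawamata, Minimal models and the Kodaira dimension of algebraic fiber spaces, J.\ Reine Angew.\ Math.\ 363 (1985), 1--46.

\bibitem[KKMS]{KKMS}
G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat, Toroidal embeddings I, Lecture Notes in Math.\ 339, Springer (1973).

\bibitem[Kol13]{Kol}
J.~Koll\'ar, Singularities of the minimal model program, Cambridge Tracts in Math.\ 200 (2013).

\bibitem[KK10]{KK}
J.~Koll\'ar, S.~Kov\'acs, Log canonical singularities are Du Bois, J.\ Amer.\ Math.\ Soc.\ 23 (2010), 791--813.

\bibitem[KM98]{KM}
J.~Koll\'ar, S.~Mori, Birational geometry of algebraic varieties, Cambridge Tracts in Math.\ 134 (1998).

\bibitem[Loo85]{Loo2}
E.~Looijenga, Semi-toric partial compactifications I, Report 8520, Catholic University Nijmegen (1985).

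\bibitem[Loo03a]{Loo3}
E.~Looijenga, Compactifications defined by arrangements I: the ball quotient case, Duke Math.\ J.\ 118 (2003), 151--187.

\bibitem[Loo03b]{Loo4}
E.~Looijenga, Compactifications defined by arrangements II: locally symmetric varieties of type IV, Duke Math.\ J.\ 119 (2003), 527--588.

\bibitem[Mar11]{Mar}
E.~Markman, A survey of Torelli and monodromy results for holomorphic-symplectic varieties, in Complex and differential geometry, Springer Proc.\ Math.\ 8 (2011), 257--322.

\bibitem[Mum77]{Mum77}
D.~Mumford, Hirzebruch's proportionality theorem in the non-compact case, Invent.\ Math.\ 42 (1977), 239--272.

\bibitem[Od21]{logmin}
Y.~Odaka, On log minimality of weak K-moduli compactifications of Calabi-Yau varieties, arXiv:2108.03832.

\bibitem[Od22]{Od22}
Y.~Odaka, Semi-toric and toroidal compactifications as log minimal models, and applications to weak K-moduli, arXiv:2203.09120.

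\bibitem[Pin90]{Pink}
R.~Pink, Arithmetical compactification of mixed Shimura varieties, Bonner Math.\ Schriften 209 (1990).

\bibitem[Ste76]{Ste}
J.~Steenbrink, Limits of Hodge structures, Invent.\ Math.\ 31 (1976), 229--257.

\bibitem[Ver13]{Ver}
M.~Verbitsky, Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds, Duke Math.\ J.\ 162 (2013), 2929--2986; erratum, ibid.\ 169 (2020).

\end{thebibliography}
\end{document}
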